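\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\res}{res}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\bA}{\mathbf A}
\newcommand{\bE}{\mathbf E}
\newcommand{\bL}{\mathbf L}
\newcommand{\X}{\mathcal X}
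\newcommand{\Xr}{\mathcal X_{d,\mathrm{red}}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\M}{\mathfrak M}
\newcommand{\m}{\mathfrak m}
\newcommand{\vp}{\varphi}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}

\begin{document}

\title{The Emerton--Gee stack is a global quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime, $K$ any finite extension of $\Q_p$, and $d\geq 1$. We prove that the Emerton--Gee stack of rank $d$ \'etale $(\vp,\Gamma)$-modules for $K$ is the quotient of an affine Noetherian formal scheme by a smooth affine group scheme. The presentation comes from a level structure on Galois cohomology. It follows that every irreducible component of the reduced stack is a quotient of an affine variety, and that every closed algebraic substack has the resolution property. We also embed each such substack in a moduli stack of quiver representations.
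\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a finite extension $K$ of $\Q_p$ and an integer $d\geq 1$. Emerton and Gee \cite{EG23} showed that \'etale $(\vp,\Gamma)$-modules of rank $d$ form a Noetherian formal algebraic stack $\X_d$ over $\Z_p$. Its versal rings are the framed deformation rings of the representations $\rb:G_K\to\GL_d(\Fb)$, and the irreducible components $\X(\sigma)$ of its reduced substack $\Xr$ are labelled by Serre weights $\sigma$. In the categorical $p$-adic Langlands program \cite{EGH}, smooth representations of $\GL_d(K)$ are expected to give complexes of sheaves on $\X_d$.

When the coefficients have residue characteristic different from $p$, the stack of Langlands parameters is by construction the quotient of a disjoint union of affine schemes by the dual group \cite{DHKM,FS,Zhu}. The study of its coherent sheaves starts from this presentation. A similar presentation exists in residue characteristic $p$ if the residual semisimplification is fixed \cite{WE18}. In both cases one chooses a basis of the representation. A family of $(\vp,\Gamma)$-modules, however, has in general no underlying representation. The algebraicity of $\X_d$ rests instead on Artin's criteria \cite{EG21}, which give neither a quotient presentation nor a supply of vector bundles.

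Presentations have been found for some parts of $\X_d$. The case $d=1$ is completely understood \cite{EG23,Pham}. For $d=2$, $p>2$ and $K$ unramified of degree $f$, Guzman, Kansal, Kountouridis, Savoie and Wang \cite{GKKSW} wrote most components $\X(\sigma)$ as quotients of $\GL_2\times\SL_2^{f-1}$ by $\mathbb G_m^{f+1}\ltimes\mathbb G_a^f$, and so computed their global functions. Kansal and Savoie \cite{KS} determined the singularities of the other components for $p>3$, using smooth-local charts. For $K$ unramified and any $d$, the sufficiently generic components are quotients of varieties by tori \cite{LLHLM}, and their global functions are computed in \cite{HJKLW,Lee}. A presentation of a dense open part of the reduced stack is an input to the categorical correspondence for $\GL_2(\Q_p)$ in \cite{DEG}. The method used for the components is to identify them with stacks of Breuil--Kisin modules. This does not extend to all of $\X_d$, because a Galois representation can have a positive-dimensional family of such lattices. To our knowledge, it was not known in general whether $\X_d$, or $\Xr$, or even each $\X(\sigma)$, is a quotient stack.

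\subsection{Main result}
We replace a basis of the representation by a basis of a cohomology group. Let $F_0=K(\mu_{2p})$, and let $F_n$ be the layer of degree $p^n$ in its cyclotomic $\Z_p$-extension. In Section \ref{twist} we fix an explicit representation $N$ of $G_K$ over $\Z_p$ with finite image. For every \'etale $(\vp,\Gamma)$-module $M$ of rank $d$ with coefficients in $A$, we show that
\[
\cH_n(M)=H^1(F_n,M\otimes N)
\]
is projective over $A[\Gal(F_n/F_0)]$, of rank $r=d\,[F_0:\Q_p]\operatorname{rank}N$. A \emph{level $n$ structure} on $M$ is a basis of this module. The pairs consisting of $M$ and a level $n$ structure form a stack $\X_{d,n}$. It is a torsor over $\X_d$ under the smooth affine group scheme
\[
G_n:A\longmapsto \GL_r\big(A[\Gal(F_n/F_0)]\big).
\]

\begin{thm*}[Theorem \ref{main}]
For all $p$, $K$ and $d$, and all sufficiently large $n$, the following hold.
\begin{enumerate}
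\item There is a Noetherian adic $\Z_p$-algebra $R$ with $\X_{d,n}\cong\Spf R$. Thus
\[
\X_d\cong[\Spf R/G_n].
\]
\item Every closed algebraic substack $\cZ\subset\X_d$ is the quotient by $G_n$ of an affine scheme of finite type. Every coherent sheaf on $\cZ$ is a quotient of a vector bundle obtained from $\cH_n$ through an algebraic representation of $\GL_{rp^n}$.
\item Every such $\cZ$ is a locally closed substack of the stack of representations of a finite acyclic quiver with three vertices.
\end{enumerate}
\end{thm*}

Parts (2) and (3) apply to $\Xr$, to all of its components, and to the potentially semistable substacks modulo any power of $p$. The single ring $R$ interpolates the framed deformation rings of all $\rb$ of dimension $d$ (Corollary \ref{ring}). Part (1) extends to reductive groups and $L$-groups (Corollary \ref{groups}).

The group $G_n$ is not reductive for $n>0$, and neither is the group in \cite{GKKSW}. This cannot be avoided when $d\geq2$. We do not give an effective value of $n$.

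\subsection{Outline of the article}
In Section \ref{lattices} we attach to every $M$ a canonical lattice $\cC(M)$ in a direct sum of copies of $M$. Unlike a Breuil--Kisin module, it is only an $A$-submodule, but it is functorial and commutes with all base changes. It is the module $(1-\vp)D^{\psi=1}$ for $D=M\otimes N$. For a single Galois representation this module goes back to Fontaine; see \cite{CC99,Col10}, and see \cite{KPX,DEG} for the operator $\psi$ in families. The twist by $N$ removes all jumps in cohomology at once, as twisting by an ample bundle does for sheaves on a projective variety. We use Drinfeld's Tate modules \cite{Dri06}, as in \cite{EG21,DEG}.

Section \ref{quotient} proves part (1). An infinite level structure turns all the operators on $M$ into infinite matrices, and we show that $M$ descends to the ring generated by their entries. So the reduced stack becomes affine at infinite level. By a theorem of Rydh it is then affine at a finite level.

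Section \ref{quivers} proves part (3). We recover $M$ from three finite subquotients of lattices, using the isomorphism $M\cong M^{\oplus p}$ given by Frobenius. The statement is modelled on the embedding of sheaves into Kronecker modules in \cite{ACK}. The argument resembles Christol's description of algebraic power series by finite automata \cite{Chr79}.

Section \ref{conclusion} assembles the results, and the Appendix rules out a presentation with a reductive group.

\subsection{Notation and conventions}
Put $F_\infty=K(\mu_{p^\infty})$, $H=\Gal(\overline K/F_\infty)$ and $\Gamma=\Gal(F_\infty/K)$, and let $\chi$ be the cyclotomic character. Fix a topological generator $\gamma$ of $\Gal(F_\infty/F_0)\cong\Z_p$, and set
\[
\xi=\gamma-1,\qquad \omega_n=\gamma^{p^n}-1.
\]
A \emph{coefficient ring} is a discrete $\Z/p^a$-algebra $A$, for some $a\geq1$. It need not be Noetherian. The letters $A$, $A'$ and $B$ denote coefficient rings.

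\subsubsection{\'Etale modules}
The ring $A\ls T$ has continuous $A$-linear operators given by $\vp(1+T)=(1+T)^p$ and $g(1+T)=(1+T)^{\chi(g)}$ for $g\in\Gamma$. A finite projective $A\ls T$-module is topologized as a summand of a free module. An \emph{\'etale $\vp$-module} is such a module $D$ with a semilinear map $\vp$ whose linearization is bijective. Equivalently, if $\vp_i=(1+T)^i\vp$, then
\[
D^{\oplus p}\longrightarrow D,\qquad (x_i)_{0\leq i<p}\longmapsto\sum_i\vp_i(x_i)
\]
is bijective. This map is then a homeomorphism. We write $\psi_i$ for the components of its inverse, and $\psi=\psi_0$. Thus $\psi_i\vp_j=\delta_{ij}$ and $\sum_i\vp_i\psi_i=1$.

Let $\bA$ be Fontaine's Cohen ring of the field of norms of $F_\infty$. It is a discrete valuation ring, finite \'etale over the $p$-adic completion of $\Z_p\ls T$, and it carries $\vp$ and $\Gamma$. Let $\bA_A$ be its base change to $A\ls T$. Then $\X_d(A)$ is the groupoid of projective $\bA_A$-modules $M$ of rank $d$, with commuting semilinear actions of $\vp$ and $\Gamma$, such that $\Gamma$ acts continuously and $M$ is an \'etale $\vp$-module over $A\ls T$. The definition in \cite{EG23} takes invariants under the torsion subgroup of $\Gamma$, which gives the same stack by Galois descent.

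\subsubsection{The stack}
We use the following results of \cite{EG23}. The stack $\X_d$ is limit preserving, so each $M\in\X_d(A)$ is a base change from a coefficient ring of finite type. It is a Noetherian formal algebraic stack, and $\Xr$ is an algebraic stack of finite type over $\F_p$. For finite $A$, the groupoid $\X_d(A)$ is that of continuous representations of $G_K$ on projective $A$-modules of rank $d$, by Fontaine's equivalence \cite{Fon90}.

A \emph{closed algebraic substack} of $\X_d$ is a closed substack that is an algebraic stack. It is of finite type over some $\Z/p^a$.

\section{\'Etale modules with a canonical lattice}\label{lattices}

\subsection{Tate modules}
The material in this subsection is due to Drinfeld \cite[\S3]{Dri06}. We include the short proofs.

\begin{defn}
A \emph{Tate module} over $A$ is a topological $A$-module $E$ isomorphic to a topological direct summand of $A\ls t$. A subset of $E$ is \emph{bounded} if, for every open submodule $U$, its image in $E/U$ lies in a finitely generated submodule. A \emph{lattice} is a bounded open $A$-submodule $L$ such that $E/L$ is projective.
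\end{defn}

A subset of $A\ls t$ is bounded if and only if it lies in some $t^{-j}A\ps t$. Continuous linear maps preserve boundedness. Since $A\ls t^{\oplus k}\cong A\ls t$ as topological $A$-modules, finite projective $A\ls T$-modules are Tate modules.

For a ring map $A\to A'$, put $E_{A'}=\varprojlim_U (E/U)\otimes_AA'$. This is an additive functor of $E$ that takes $A\ls t$ to $A'\ls t$. On finite projective $A\ls T$-modules it is extension of scalars to $A'\ls T$. For an open submodule $U$, let $U_{A'}$ be the closure of its $A'$-span in $E_{A'}$, which is the kernel of $E_{A'}\to(E/U)\otimes_AA'$. If $U$ is bounded, or is a lattice, then the same holds for $U_{A'}$.

\begin{lemma}\label{basic}\leavevmode
\begin{enumerate}
\item If $L'\subset L$ are lattices, then $L/L'$ is finite projective, and its formation commutes with base change.
\item Let $B\subset A$, and let $E$ be a Tate module over $B$. Then $E$ is a closed subspace of $E_A$, and a subset of $E$ is bounded if and only if it is bounded in $E_A$. Every lattice $L\subset E$ satisfies $L=E\cap L_A$.
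\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $L/L'$ is the kernel of the surjection $E/L'\to E/L$ of projective modules. It is thus a summand of $E/L'$ contained in a finitely generated submodule, which proves the claim. The first assertions of (2) hold for $B\ls t$ and pass to summands. The last holds because $E/L$ is projective and so injects into $(E/L)\otimes_BA$.
\end{proof}

A topological $A$-linear automorphism $t$ of $E$ is a \emph{contraction} if, for every bounded set $\Sigma$ and open submodule $U$, we have $t^j\Sigma\subset U$ for all large $j$. An automorphism is a contraction as soon as one of its positive powers is.

\begin{lemma}\label{contraction}
Let $E$ be a Tate module with a lattice $L$ and a contraction $t$.
\begin{enumerate}
\item If $tL\subset L$, there is a $t$-equivariant topological isomorphism from $(L/tL)\ls t$ to $E$ that takes $(L/tL)\ps t$ onto $L$.
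\item In all cases $E$ is a finite projective $A\ls t$-module, with its usual topology.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The lattices $t^jL$ form a basis of neighbourhoods of $0$ and exhaust $E$. Choose a linear section $s$ of $L\to L/tL$, and send $\sum x_jt^j$ to $\sum t^js(x_j)$.

(2) Choose $m$ prime to $p$ with $t^mL\subset L$. By (1), $E$ is finite projective over $A\ls{t^m}$. The ring $A\ls t$ is finite \'etale over $A\ls{t^m}$, so the $A\ls t$-module $E$ is a summand of $A\ls t\otimes_{A\ls{t^m}}E$.
\end{proof}

\begin{lemma}\label{flat}
Let $A$ be Noetherian, and let $E$ be a finite projective $A\ls T$-module. A bounded open $A$-submodule $L$ with $E/L$ flat over $A$ is a lattice.
\end{lemma}

\begin{proof}
Choose $m>0$ with $T^mL\subset L$. The module $T^{-m}L/L$ is finitely generated. It is also flat, being the kernel of a surjection $E/L\to E/T^{-m}L\cong E/L$. So it is projective. The submodules $T^{-jm}L/L$ then exhaust $E/L$ with projective successive quotients.
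\end{proof}

\subsection{The heart of an \'etale \texorpdfstring{$\vp$}{phi}-module}
Let $D$ be an \'etale $\vp$-module over $A\ls T$, where $p^aA=0$. For an $A$-submodule $L$, put
\[
\Phi L=\bigoplus_i\vp_i(L)=\{x\in D:\psi_i(x)\in L\text{ for all }i\}.
\]
Put $v=T^{p^{a-1}}$. Since $\vp(T)\equiv T^p \bmod p$, we have $\vp(v)=v^p$, and so $\Phi(v^jL)=v^{pj}\Phi L$.

Let $\M\subset D$ be a bounded open $A\ps T$-submodule, and choose $c\geq1$ with $v^c\M\subset\Phi\M\subset v^{-c}\M$. Then
\begin{equation}\label{est1}
v^{pj+c}\M\subset\Phi(v^j\M)\subset v^{pj-c}\M\qquad(j\in\Z),
\end{equation}
and in particular
\begin{equation}\label{est2}
\Phi(v^j\M)\subset v^{j+1}\M,\qquad v^{-j-1}\M\subset\Phi(v^{-j}\M)\qquad(j>c).
\end{equation}
Write $D^\vee$ for the dual \'etale $\vp$-module over $A\ls T$.

\begin{lemma}\label{psi}\leavevmode
\begin{enumerate}
\item The map $1-\vp:D\to D$ is open, and $D^{\psi=1}$ is bounded.
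\item The $A$-module $D/(\psi-1)D$ is finitely generated. For every $A$-algebra $A'$ we have, functorially in $A'$,
\[
\Hom_A\big(D/(\psi-1)D,A'\big)=(D^\vee_{A'})^{\vp=1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{est2}), the series $\sum\vp^k$ inverts $1-\vp$ on $v^j\M$ for $j>c$. Also by (\ref{est2}), each $x\in D$ satisfies $\psi^k(x)\in v^{-c-1}\M$ for large $k$. This proves (1).

Since $(\psi-1)\vp=1-\vp$, the submodule $(\psi-1)D$ is open. The bounded module $v^{-c-1}\M$ surjects onto the quotient, which is therefore finitely generated.

Finally, consider the pairing $\{x,y\}=\res\big(\langle x,y\rangle\,dT/(1+T)\big)$. It identifies $D^\vee_{A'}$ with the continuous $A$-linear maps $D\to A'$, as one checks on free modules. The functional $f\mapsto\res(f\,dT/(1+T))$ is $\psi$-invariant: this is standard over $\Z_p$ \cite[\S I.2]{Col10}, and it extends to $A'\ls T$ by linearity and continuity. Since $\psi\langle\vp x,y\rangle=\langle x,\psi y\rangle$, we get $\{\vp x,y\}=\{x,\psi y\}$. This proves (2).
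\end{proof}

\begin{defn}
The \emph{heart} of $D$ is
\[
C(D)=D^{\psi=0}\cap(1-\vp)D=(1-\vp)D^{\psi=1}.
\]
\end{defn}

Note that $D^{\psi=0}=\bigoplus_{i\neq0}\vp_i(D)\cong D^{\oplus(p-1)}$ as a Tate module.

\begin{prop}\label{heart}
Suppose that $A$ is Noetherian and that, for each maximal ideal $\m$, neither $D_{A/\m}$ nor its dual has a nonzero $\vp$-fixed vector. Then $C(D)$ is a lattice in $D^{\psi=0}$. For every $A$-algebra $A'$, the map $1-\vp$ is injective on $D_{A'}$, we have $C(D_{A'})=C(D)_{A'}$, and
\[
D_{A'}^{\psi=0}/C(D_{A'})\xrightarrow{\ \sim\ }D_{A'}/(1-\vp)D_{A'}.
\]
\end{prop}

\begin{proof}
Put $\overline D=D/(1-\vp)D$. We first show that $\overline D$ is flat. The $A$-module $D$ is flat, so by induction on length $1-\vp$ is injective on $D\otimes_AJ$ for every $A$-module $J$ of finite length. Now let $J$ be finitely generated. Then $A\ls T\otimes_AJ=J\ls T$, and $J$ injects into $\prod_{\m,k}J/\m^kJ$. Hence $D\otimes_AJ$ injects into $\prod_{\m,k}D\otimes_AJ/\m^kJ$, and $1-\vp$ is injective on $D\otimes_AJ$. Thus $1-\vp$ is injective on $D$ and $\operatorname{Tor}_1^A(\overline D,J)=0$, as required.

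By Lemma \ref{psi}(2) and Nakayama's lemma, $\psi-1$ is surjective on $D$. Given $x\in D$, choose $y$ with $(\psi-1)y=\psi x$. Then $x-(1-\vp)y$ lies in $D^{\psi=0}$. So we have exact sequences
\[
0\to D\xrightarrow{1-\vp}D\to\overline D\to0,\qquad
0\to C(D)\to D^{\psi=0}\to\overline D\to0.
\]
The module $C(D)$ is open and bounded by Lemma \ref{psi}(1), hence a lattice by Lemma \ref{flat}. In particular $\overline D$ is discrete and projective. As $1-\vp$ is open, both sequences split as sequences of Tate modules. They stay split exact after base change, which gives the other assertions.
\end{proof}

\subsection{The twist}\label{twist}
Let $q$ be the cardinality of the residue field of $F_\infty$, which is finite. Fix a prime $\ell>q^d$ and a uniformizer $\varpi$ of $K$. Let $N$ be the module of $\Z_p$-valued functions with sum zero on the roots of $x^\ell-\varpi$. Since $\ell>p$, it is a self-dual representation of $G_K$ of rank $\ell-1$.

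\begin{lemma}\label{noinv}
If $V$ is a $d$-dimensional representation of $H$ over $\Fb$, then $V\otimes N$ and its dual have no nonzero $H$-invariant vector.
\end{lemma}

\begin{proof}
Since $\ell\nmid p(p-1)$, the inertia subgroup of $H$ permutes the roots through a surjection onto $\mu_\ell$. So it acts on $N\otimes\Fb$ by the nontrivial characters of $\mu_\ell$. The set of characters occurring in an $H$-subrepresentation is stable under $\theta\mapsto\theta^q$, and $q$ has order greater than $d$ modulo $\ell$. Thus every nonzero $H$-subrepresentation of $N\otimes\Fb$ has dimension greater than $d$, and it receives no nonzero map from $V$ or $V^\vee$.
\end{proof}

Let $\mathbf D(N)$ be the $(\vp,\Gamma)$-module of $N$, and fix an $\bA$-basis $(n_j)$ of it. For $M\in\X_d(A)$, write $M\otimes N=M\otimes_{\bA}\mathbf D(N)$. Put
\[
e=(p-1)(\ell-1),\qquad E(M)=M^{\oplus e}.
\]
There is an isomorphism of Tate modules
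\begin{equation}\label{ident}
E(M)\xrightarrow{\ \sim\ }(M\otimes N)^{\psi=0},\qquad
(x_{ij})\longmapsto\sum_{i=1}^{p-1}\sum_{j=1}^{\ell-1}\vp_i(x_{ij}\otimes n_j),
\end{equation}
which is functorial in $M$ and compatible with base change.

\begin{defn}
Let $\cC(M)\subset E(M)$ be the preimage of $C(M\otimes N)$ under (\ref{ident}).
\end{defn}

\begin{prop}\label{canonical}
For every coefficient ring $A$ and every $M\in\X_d(A)$, the conclusions of Proposition \ref{heart} hold for $D=M\otimes N$. In particular $\cC(M)$ is a lattice in $E(M)$ that is functorial in $M$ and commutes with arbitrary base change.
\end{prop}

\begin{proof}
The conclusions are stable under base change, so we may assume that $A$ is of finite type. For a maximal ideal $\m$, the field $A/\m$ is finite, and $M_{A/\m}$ corresponds to a representation $V$ of $G_K$. The $\vp$-fixed vectors of $D_{A/\m}$ are $(V\otimes N)^H$. The trace form identifies the dual of $D$ over $A\ls T$ with its dual over $\bA_A$, so the $\vp$-fixed vectors of $D^\vee_{A/\m}$ are the $H$-invariants of $(V\otimes N)^\vee$. Both spaces vanish by Lemma \ref{noinv}.
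\end{proof}

\subsection{Descent to a subring}

\begin{defn}
The \emph{structure operators} on $E(M)=M^{\oplus e}$ are the elements of $\bA$ and of $\Gamma$ and the maps $\vp_i$, $\psi_i$, all acting diagonally, together with the $e\times e$ matrix units.
\end{defn}

These operators are continuous and $A$-linear. A continuous $A$-linear map $E(M)\to E(M')$ commutes with all of them if and only if it equals $u^{\oplus e}$ for a homomorphism $u:M\to M'$ of $(\vp,\Gamma)$-modules.

\begin{prop}\label{descent}
Let $\cZ\subset\X_d$ be a closed substack, $B\subset A$ a subring, and $M\in\cZ(A)$. Let $E'$ be a Tate module over $B$ that has a lattice, and fix an isomorphism $E'_A\cong E(M)$. Suppose that $E'\subset E(M)$ is stable under the structure operators. Then there are $M'\in\cZ(B)$ and an isomorphism $M'_A\cong M$ that identifies $E(M')$ with $E'$.
\end{prop}

\begin{proof}
The operator $T$ is a contraction of $E(M)$, and $T^{\pm1}$ preserve $E'$. By Lemma \ref{basic}(2), $T$ is a contraction of $E'$. By Lemma \ref{contraction}(2), $E'$ is finite projective over $B\ls T$, and by continuity this module structure is the restriction of the one on $E(M)$. So $E'$ is an $\bA_B$-submodule of $E(M)$. It is finite projective because $\bA_B$ is finite \'etale over $B\ls T$.

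The matrix units give $E'=(M')^{\oplus e}$ with $M'\subset M$ and
\[
\bA_A\otimes_{\bA_B}M'=M'_A=M.
\]
The locus in $\Spec\bA_B$ where $M'$ does not have rank $d$ is given by an idempotent. That idempotent vanishes in $\bA_A\supset\bA_B$, so $M'$ has rank $d$. The actions of $\vp$ and $\Gamma$ restrict to $M'$. The second is continuous since $M'$ has the subspace topology, and the first is \'etale since $M'$ is stable under all $\vp_i$ and $\psi_i$. Hence $M'\in\X_d(B)$.

The preimage of $\cZ$ in $\Spec B$ is a closed subscheme through which $\Spec A$ factors. As $B\subset A$, it is all of $\Spec B$.
\end{proof}

\section{The stack as a quotient of an affine formal scheme}\label{quotient}

\subsection{Level structures}
The group $\Gamma$ preserves $(M\otimes N)^{\psi=0}$ and $C(M\otimes N)$. We transport the operators $\xi$ and $\omega_n$ to $E(M)$ by (\ref{ident}). They preserve $\cC(M)$. They should not be confused with the operators coming from the diagonal action of $\Gamma$.

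The next lemma adapts a standard argument \cite{CC98,Her98} to families.

\begin{lemma}\label{xi}
For every $M\in\X_d(A)$, the operator $\xi$ is a contraction of $E(M)$.
\end{lemma}

\begin{proof}
Put $D=M\otimes N$ and $\gamma_n=\gamma^{p^n}$, and let $\M\subset D$ be a finitely generated open $A\ps T$-submodule. For large $n$ we have $\gamma_n(T)/T\in1+T^2A\ps T$, and by continuity $\omega_n$ maps the generators of $\M$ into $T^2\M$. Fix such an $n$. Then
\[
\omega_n(T^j\M)\subset T^{j+2}\M\qquad(j\in\Z).
\]
Write $\chi(\gamma_n)=1+p^ku$ with $u\in\Z_p^\times$. We have
\[
D^{\psi=0}=\bigoplus_{0<i<p^k,\ p\nmid i}(1+T)^i\vp^k(D),
\]
and $\omega_n\big((1+T)^i\vp^k(x)\big)=(1+T)^i\vp^k(\theta_ix)$, where
\[
\theta_i=\big((1+T)^{iu}-1\big)+(1+T)^{iu}\omega_n.
\]
The first term $b_i$ is $T$ times a unit of $\Z_p\ps T$. So $\theta_i=b_i(1+\delta_i)$, where $\delta_i(T^j\M)\subset T^{j+1}\M$ for all $j$. It follows that $\theta_i$ maps $T^j\M$ bijectively onto $T^{j+1}\M$. Thus $\omega_n$ is a contraction of $D^{\psi=0}$.

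Since $\omega_n\equiv\xi^{p^n}\bmod p$, we have $\xi^{p^{n+a-1}}=\omega_n^{p^{a-1}}$ when $p^aA=0$. So $\xi$ is a topological automorphism and a contraction.
\end{proof}

\begin{defn}
Let $\cH_n(M)=H^1(F_n,M\otimes N)$ be the first cohomology of the Herr complex, that is, of the Koszul complex of the operators $\vp-1$ and $\omega_n$ on $M\otimes N$.
\end{defn}

For finite $A$ this complex computes the Galois cohomology of $F_n$ \cite{Her98}.

\begin{prop}\label{projective}
Put $r=d(\ell-1)[F_0:\Q_p]$, and let $M\in\X_d(A)$.
\begin{enumerate}
\item The module $\cC(M)$ is projective of rank $r$ over $A\ps\xi$, and $E(M)=\cC(M)[1/\xi]$ with the $\xi$-adic topology.
\item There is a functorial isomorphism $\cH_n(M)\cong\cC(M)/\omega_n\cC(M)$. Hence $\cH_n(M)$ is projective of rank $r$ over $A[\Gal(F_n/F_0)]$ and commutes with base change.
\end{enumerate}
\end{prop}

\begin{proof}
Apart from the rank, (1) follows from Lemmas \ref{xi} and \ref{contraction}(1). By Proposition \ref{canonical}, the Herr complex is quasi-isomorphic to
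\[
E(M)/\cC(M)\xrightarrow{\ \omega_n\ }E(M)/\cC(M)
\]
in degrees $1$ and $2$. A power of $\omega_n$ equals a power of $\xi$, so $\omega_n$ is bijective on $E(M)$. Therefore $H^0=H^2=0$, and $H^1=\omega_n^{-1}\cC(M)/\cC(M)\cong\cC(M)/\omega_n\cC(M)$.

To compute the rank we may assume that $A$ is of finite type, and then that it is a finite field. The local Euler characteristic formula now gives $\dim\cC(M)/\xi\cC(M)=\dim\cH_0(M)=r$.
\end{proof}

As $\xi$ is nilpotent in $A[\Gal(F_n/F_0)]$, level $n$ structures exist Zariski locally on $\Spec A$. So $\X_{d,n}\to\X_d$ is a $G_n$-torsor. Reduction modulo $\omega_n$ defines affine morphisms $\X_{d,n+1}\to\X_{d,n}$.

\subsection{Affineness at large level}

\begin{prop}\label{affine}
For all large $n$, there is a Noetherian adic ring $R$ with $\X_{d,n}\cong\Spf R$.
\end{prop}

We first treat the reduced stack at infinite level. Put $\cZ=\Xr$ and $\cZ_n=\cZ\times_{\X_d}\X_{d,n}$. The limit $\cZ_\infty=\varprojlim_n\cZ_n$ is an algebraic stack, affine over $\cZ$. The ideals $(\omega_n)$ are cofinal with the powers of $\xi$ in $A\ps\xi$. So the points of $\cZ_\infty(A)$ are the pairs $(M,\beta)$, where $M\in\cZ(A)$ and $\beta:A\ps\xi^{\oplus r}\to\cC(M)$ is an $A\ps\xi$-linear isomorphism.

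\begin{lemma}\label{infinite}
The stack $\cZ_\infty$ is an affine scheme.
\end{lemma}

\begin{proof}
Let $(M,\beta)\in\cZ_\infty(A)$. Then $\beta$ extends to a topological isomorphism $A\ls\xi^{\oplus r}\cong E(M)$. For each structure operator $f$, the continuous map $\beta^{-1}f\beta$ is determined by its matrix in the monomial topological basis of $A\ls\xi^{\oplus r}$. We call the entries of all these matrices the \emph{coordinates} of $(M,\beta)$. They are invariant under isomorphism and commute with base change, so they are global functions on $\cZ_\infty$. Let $B\subset H^0(\cZ_\infty,\mathcal O)$ be the subring they generate, and let $\alpha:\cZ_\infty\to\Spec B$ be the resulting map.

Two pairs $(M,\beta)$ and $(M',\beta')$ with the same coordinates are uniquely isomorphic. Indeed, $\beta'\beta^{-1}:E(M)\to E(M')$ commutes with the structure operators, so it is $u^{\oplus e}$ for a unique isomorphism $u:M\to M'$.

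Since $\cZ_\infty$ is quasi-compact, there is a smooth surjection $\Spec A\to\cZ_\infty$. Let $(M,\beta)$ be the corresponding pair. Then $B\subset A$, and the coordinates of $(M,\beta)$ lie in $B$. By continuity, the closed subgroup $E'=\beta(B\ls\xi^{\oplus r})$ is stable under the structure operators. Proposition \ref{descent} gives $M'\in\cZ(B)$ with $E(M')=E'$. By Proposition \ref{canonical} and Lemma \ref{basic}(2),
\[
\cC(M')=E'\cap\cC(M)=\beta(B\ps\xi^{\oplus r}).
\]
The operator $\xi$ on $E(M')$ is the restriction of that on $E(M)$. So $\beta$ restricts to a basis $\beta'$ of $\cC(M')$, and $(M',\beta')$ defines a map $s:\Spec B\to\cZ_\infty$.

The coordinates of $(M',\beta')$ are the chosen generators of $B$, so $\alpha\circ s$ is the identity. For any point $x$ of $\cZ_\infty$, the points $x$ and $s(\alpha(x))$ then have the same coordinates, and hence are uniquely isomorphic. Thus $\alpha$ is an isomorphism.
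\end{proof}

\begin{proof}[Proof of Proposition \ref{affine}]
We use the following case of \cite[Theorem C]{Ryd15}. If an inverse system of quasi-compact quasi-separated algebraic stacks has affine transition maps and its limit is an affine scheme, then all sufficiently late terms are affine schemes. With Lemma \ref{infinite}, this shows that $\cZ_n$ is an affine scheme for all large $n$. Fix such an $n$.

Choose a smooth surjection $\Spf S\to\X_d$, where $S$ is a Noetherian adic ring, and let $I$ be its largest ideal of definition. The formation of $I$ commutes with smooth adic maps. So the subschemes $\Spec S/I^j$ descend to closed algebraic substacks $\cZ^{(j)}\subset\X_d$, with $\cZ^{(1)}=\cZ$ and $\X_d=\varinjlim\cZ^{(j)}$.

The preimage of $\cZ^{(j)}$ in $\X_{d,n}$ is a Noetherian algebraic stack and a nilpotent thickening of $\cZ_n$. A thickening of an affine scheme is an affine scheme (see the section on thickenings in \emph{More on Morphisms of Stacks}, and Tag 06AD, in \cite{Stacks}). Write this preimage as $\Spec R_j$. Since $G_n$ is flat, the kernel of the surjection $R_{j'}\to R_j$ is the $j$-th power of the kernel of $R_{j'}\to R_1$, for $j'\geq j$. By \cite[Chap.~0, 7.2.7--7.2.8]{EGA}, the ring $R=\varprojlim R_j$ is Noetherian and adic, and $\Spf R=\varinjlim\Spec R_j=\X_{d,n}$.
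\end{proof}

\section{Passage to quiver representations}\label{quivers}

In this section $\cZ$ is any closed algebraic substack of $\X_d$. We fix $a$ with $p^a=0$ on $\cZ$, work over $\Z/p^a$, and put $v=T^{p^{a-1}}$. We regard $E(M)=M^{\oplus e}$ as an \'etale $\vp$-module for the diagonal structure.

\subsection{The quiver}
Let $\Gamma_0$ be a finite set of topological generators of $\Gamma$ that contains $1$. The ring $\bA/p^a$ is an \'etale $\vp$-module over $(\Z/p^a)\ls T$. By (\ref{est2}), it has a $\psi$-stable bounded open $(\Z/p^a)\ps T$-submodule $\mathfrak B$ that contains $T^{-1}$. Let $S$ be the finitely generated $(\Z/p^a)\ps T$-module of formal sums
\[
\sum_{g,\epsilon}b_{g,\epsilon}\,g\,\epsilon\qquad(b_{g,\epsilon}\in\mathfrak B),
\]
where $g$ runs over $\Gamma_0$ and $\epsilon$ over the matrix units. The elements of $S$ act on every $E(M)$.

\begin{lemma}\label{selfsimilar}
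For $f\in S$ and $0\leq i,j<p$, there is $f_{ij}\in S$ such that $\psi_if\vp_j=f_{ij}$ on every $E(M)$.
\end{lemma}

\begin{proof}
We have $\psi_i\,(b\,g\,\epsilon)\,\vp_j=\psi\big((1+T)^{\chi(g)j-i}\,b\big)\,g\,\epsilon$.
\end{proof}

\begin{lemma}\label{uniform}
There is $c\geq1$ such that, for every $A$ and every $M\in\cZ(A)$, some bounded open $A\ps T$-submodule $\M\subset E(M)$ satisfies
\[
v^c\M\subset\cC(M)\subset v^{-c}\M,\quad
v^c\M\subset\Phi\M\subset v^{-c}\M,\quad
S\M\subset v^{-c}\M.
\]
\end{lemma}

\begin{proof}
For a single $M$, any $\M$ works for some $c$. A value of $c$ that works for $M$ works for $M_{A'}$, with the submodule $\M_{A'}$. Conversely, suppose that $A\subset A'$ and that $c$ works for $M_{A'}$ with a submodule $\M'$. Then it works for $M$ with $\M'\cap E(M)$, by Lemma \ref{basic}(2). It therefore suffices to choose $c$ for a smooth surjection from an affine scheme to $\cZ$, since every point of $\cZ$ lifts to that scheme after a faithfully flat extension.
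\end{proof}

Fix such a $c$. For $M\in\cZ(A)$ we have functorial lattices
\[
L_0=v^{5c}\cC(M),\qquad L_1=v^{-5c}\cC(M),\qquad L_2=v^{-10c}\cC(M).
\]

\begin{lemma}\label{chain}\leavevmode
\begin{enumerate}
\item $\Phi L_0\subset L_0\subset L_1\subset L_2\subset\Phi L_2$.
\item $SL_1\subset L_2$, \ $S\Phi L_0\subset L_0$, and $v^{13c}SL_1\subset L_0$.
\item The lattices $\Phi^kL_0$ form a basis of neighbourhoods of $0$. Each element of $E(M)$ lies in $\Phi^kL_1$ for all large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\M$ as in Lemma \ref{uniform}, we have
\begin{gather*}
v^{6c}\M\subset L_0\subset v^{4c}\M,\qquad
v^{-4c}\M\subset L_1\subset v^{-6c}\M,\\
v^{-9c}\M\subset L_2\subset v^{-11c}\M.
\end{gather*}
By (\ref{est1}), $\Phi L_0\subset v^{7c}\M$ and $\Phi L_2\supset v^{-17c}\M$. This gives (1). Since $g(v)/v$ is a unit of $\Z_p\ps T$, we have $S(v^j\M)\subset v^{j-c}\M$ for all $j$, which gives (2). Part (3) follows from (\ref{est2}).
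\end{proof}

Choose a finite set $S_0\subset S$ that generates the finite group $S/v^{13c}S$. Let $Q$ be the quiver whose representations consist of three modules $U,W,V$ and maps
\[
\iota:U\to W,\qquad \pi,\psi_0,\dots,\psi_{p-1}:W\to V,\qquad f:U\to V\quad(f\in S_0).
\]
Let $\Rep(Q)$ be the stack of its representations in finite projective modules. For each dimension vector, it is the quotient of an affine space by a product of three general linear groups. Let $\Rep^\circ(Q)$ be the open substack on which $\pi$ is surjective, and $\iota$ and $\Psi=(\psi_i)_i:W\to V^{\oplus p}$ are injective with projective cokernel.

\begin{defn}
For $M\in\cZ(A)$, let $\cF(M)$ be the representation
\[
U=L_1/\Phi L_0,\qquad W=L_2/\Phi L_0,\qquad V=L_2/L_0,
\]
in which $\iota$ and $\pi$ are induced by the identity, and the other arrows by the operators of the same name.
\end{defn}

The arrows are well defined by Lemma \ref{chain}. The cokernels of $\iota$ and $\Psi$ are $L_2/L_1$ and $\Phi L_2/L_2$. By Lemma \ref{basic}(1), we obtain a morphism $\cF:\cZ\to\Rep^\circ(Q)$.

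\subsection{The embedding}

\begin{prop}\label{embedding}
For $M,M'\in\cZ(A)$, the map
\[
\Hom_{\vp,\Gamma}(M,M')\longrightarrow\Hom_Q(\cF(M),\cF(M'))
\]
is bijective. The morphism $\cF:\cZ\to\Rep^\circ(Q)$ is a closed immersion.
\end{prop}

The proof needs two lemmas. The first recovers the Tate module, and the second recovers the structure operators.

\begin{lemma}\label{reconstruct}
To each $x=(U,W,V)\in\Rep^\circ(Q)(A)$ one can attach a Tate module $\bE(x)$, an isomorphism $(\psi_i)_i:\bE(x)\to\bE(x)^{\oplus p}$, and lattices $\bL_-\subset\bL_0,\bL_1\subset\bL_2$ with
\[
U=\bL_1/\bL_-,\qquad W=\bL_2/\bL_-,\qquad V=\bL_2/\bL_0.
\]
The construction commutes with base change and is functorial for all homomorphisms of representations. For $x=\cF(M)$ it gives $E(M)$, with its maps $\psi_i$ and the lattices $\Phi L_0,L_0,L_1,L_2$, functorially in $M$.
\end{lemma}

\begin{proof}
Put $W_0=V$, $W_1=W$, $\pi_1=\pi$ and $\Psi_1=\Psi$. Given $\pi_j:W_j\to W_{j-1}$ and $\Psi_j:W_j\to W_{j-1}^{\oplus p}$, define
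\[
W_{j+1}=\{(w,w')\in W_j\times W_j^{\oplus p}:\Psi_j(w)=\pi_j^{\oplus p}(w')\},
\]
and let $\pi_{j+1}$ and $\Psi_{j+1}$ be the two projections. By induction, $\pi_j$ is surjective, $\Psi_j$ is injective with cokernel $\coker\Psi$, and $W_j$ is finite projective and commutes with base change.

Put $\bL_2=\varprojlim W_j$. The maps $\Psi_j$ give an open embedding $\bL_2\to\bL_2^{\oplus p}$ with cokernel $\coker\Psi$. Applying it in each coordinate, define
\[
\bE(x)=\varinjlim\big(\bL_2\to\bL_2^{\oplus p}\to\bL_2^{\oplus p^2}\to\cdots\big),
\]
with $\bL_2$ open. The module $\bL_2$ is a countable product of finite projective modules, and $\bE(x)/\bL_2$ is a countable direct sum of such modules. So $\bE(x)$ is a Tate module and $\bL_2$ is a lattice. Let $\bL_-$ and $\bL_0$ be the kernels of the maps from $\bL_2$ to $W$ and to $V$, and let $\bL_1$ be the preimage of $\iota(U)$.

Index the coordinates of $\bL_2^{\oplus p^k}$ by words of length $k$ in $\{0,\dots,p-1\}$, so that the transition maps append a letter. Sorting words by their first letter gives the isomorphism $\bE(x)\cong\bE(x)^{\oplus p}$. Each step is functorial and commutes with base change.

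For $x=\cF(M)$, induction gives $W_j=L_2/\Phi^jL_0$, with $\Psi_j$ the inclusion into $\Phi L_2/\Phi^jL_0\cong W_{j-1}^{\oplus p}$. By Lemma \ref{chain}(3), $\bL_2=L_2$ and $\bE(x)=\bigcup_k\Phi^kL_2=E(M)$.
\end{proof}

\begin{lemma}\label{rigid}
Let $M,M'\in\cZ(A)$. Let $E$ be either $E(M)$ or $E(M)\oplus E(M')$, with operators and lattices taken componentwise in the second case. Let $E'\subset E$ be a closed subgroup, stable under all $\vp_i$ and $\psi_i$, such that
\[
f(E'\cap L_1)\subset E'+L_0\qquad\text{for all }f\in S_0.
\]
Then $E'$ is stable under all structure operators.
\end{lemma}

\begin{proof}
We claim that
\[
f(E'\cap\Phi^kL_1)\subset E'+\Phi^kL_0\qquad(f\in S,\ k\geq0).
\]
For $k=0$ this follows from the hypothesis and the inclusion $v^{13c}SL_1\subset L_0$. Assume it for $k$, and let $y\in E'\cap\Phi^{k+1}L_1$. Then each $\psi_jy$ lies in $E'\cap\Phi^kL_1$, and Lemma \ref{selfsimilar} gives
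\[
fy=\sum_{i,j}\vp_i\big(f_{ij}\,\psi_jy\big)\in\sum_i\vp_i(E'+\Phi^kL_0)\subset E'+\Phi^{k+1}L_0.
\]
This proves the claim.

Since $E'$ is closed, the claim and Lemma \ref{chain}(3) show that $E'$ is stable under $S$. It is thus stable under the matrix units, under $\Gamma_0$, and under $\mathfrak B$, which generates the ring $\bA/p^a$. The monoid generated by $\Gamma_0$ is dense in the profinite group $\Gamma$, so $E'$ is stable under $\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{embedding}]
Let $u:M\to M'$ be a homomorphism. By Lemma \ref{reconstruct}, $\bE(\cF(u))=u^{\oplus e}$. So the map on homomorphisms is injective.

Now let $h:\cF(M)\to\cF(M')$ be a homomorphism, and put $\tilde h=\bE(h)$. The map $\tilde h:E(M)\to E(M')$ is continuous and $A$-linear, and it commutes with the $\psi_i$, hence with the $\vp_i$. It preserves the four lattices and induces $h$. Since $h$ commutes with each arrow $f\in S_0$, we have $f\tilde h(y)\equiv\tilde hf(y)\bmod L_0$ for $y\in L_1$. Thus Lemma \ref{rigid} applies to the graph of $\tilde h$. It follows that $\tilde h$ commutes with the structure operators. So $\tilde h=u^{\oplus e}$ and $h=\cF(u)$ for some $u$. In particular $\cF$ is a monomorphism.

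To show that $\cF$ is a closed immersion, let $x:\Spec A_0\to\Rep^\circ(Q)$ be any morphism, and put $Y=\cZ\times_{\Rep^\circ(Q)}\Spec A_0$. This is a subsheaf of $\Spec A_0$. It is also a quasi-compact algebraic stack, because $\Rep(Q)$ has affine diagonal. Choose a smooth surjection $\Spec A\to Y$, corresponding to $M\in\cZ(A)$ and an isomorphism $x_A\cong\cF(M)$. Let $B$ be the image of $A_0$ in $A$. Then $Y\subset\Spec B$, and it remains to prove the reverse inclusion.

Put $E'=\bE(x_B)$. By Lemma \ref{reconstruct}, $E'_A=E(M)$, and $E'$ is stable under the $\vp_i$ and $\psi_i$. By Lemma \ref{basic}(2), $E'$ is closed and $E'\cap L_1=\bL_1$. The arrows $f\in S_0$ are defined over $B$, so $f(\bL_1)\subset\bL_2+L_0$. Lemma \ref{rigid} and Proposition \ref{descent} now give $M'\in\cZ(B)$ with $E(M')=E'$.

The lattices $\Phi L_0,L_0,L_1,L_2$ of $M'$ agree with $\bL_-,\bL_0,\bL_1,\bL_2$ after base change to $A$. By Lemma \ref{basic}(2), they agree. This identifies the three modules of $\cF(M')$ with those of $x_B$, and the arrows agree because they do so over $A$. Thus $x_B\cong\cF(M')$, and $Y=\Spec B$.
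\end{proof}

\section{Conclusion}\label{conclusion}

As an $A$-module, $\cH_n(M)$ is projective of rank $rp^n$. It thus defines a vector bundle $\cH_n$ on $\X_d$. For an algebraic representation $W$ of $\GL_{rp^n}$ on a finite free $\Z_p$-module, write $W(\cH_n)$ for the associated bundle.

\begin{thm}\label{main}
Let $p$ be a prime, $K/\Q_p$ a finite extension, and $d\geq1$. For all sufficiently large $n$, the following hold.
\begin{enumerate}
\item There is a Noetherian adic $\Z_p$-algebra $R$ with $\X_{d,n}\cong\Spf R$, and $\X_d\cong[\Spf R/G_n]$.
\item Every closed algebraic substack $\cZ\subset\X_d$ is the quotient by $G_n$ of an affine scheme of finite type. Every coherent sheaf on $\cZ$ is a quotient of $W(\cH_n)|_{\cZ}$ for some $W$.
\item Every such $\cZ$ is a locally closed substack of $\Rep(Q)$, for a finite acyclic quiver $Q$ with three vertices that depends on $\cZ$. The embedding is fully faithful on all homomorphisms of $(\vp,\Gamma)$-modules.
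\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Proposition \ref{affine}, and part (3) is Proposition \ref{embedding}. The preimage of $\cZ$ in $\Spf R$ is $\Spec R/J$ for an open ideal $J$, which gives the first assertion of (2).

Put $m=rp^n$, and regard $\xi$ as an $m\times m$ matrix acting on $\Z_p[\Gal(F_n/F_0)]^{\oplus r}$. Its centralizer in $\GL_m$ is $G_n$. So conjugation gives a monomorphism of finite type from $\GL_m/G_n$ to the affine space of matrices, and $\GL_m/G_n$ is quasi-affine by Zariski's main theorem. The composite
\[
\lambda:\cZ\to BG_n\to B\GL_m
\]
is an affine morphism followed by a quasi-affine one. Hence $\lambda^*\lambda_*\mathcal G\to\mathcal G$ is surjective for every coherent sheaf $\mathcal G$. The representation $\lambda_*\mathcal G$ is the union of its subrepresentations that are finite over $\Z_p$, and each of those is a quotient of a representation on a finite free $\Z_p$-module \cite[\S\S1.5, 2.2]{Ser68}. As $\mathcal G$ is coherent and $\cZ$ is quasi-compact, one of them generates $\mathcal G$.
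\end{proof}

\begin{cor}\label{ring}
Let $R$ be as in Theorem \ref{main}, let $I$ be its largest ideal of definition, and put $g=r^2p^n$.
\begin{enumerate}
\item The irreducible components $Y_\sigma$ of $\Spec(R/I\otimes_{\F_p}\Fb)$ are indexed by the Serre weights $\sigma$, and $\X(\sigma)\cong[Y_\sigma/G_n]$.
\item Let $\m\subset R$ be a maximal ideal, and let $\rb$ be the corresponding representation over the finite field $R/\m$. Then
\[
\widehat R_\m\ps{x_1,\dots,x_{d^2}}\cong R^\square_{\rb}\ps{y_1,\dots,y_g}.
\]
Every $d$-dimensional representation over $\Fb$ comes from such an $\m$.
\item The ring $R$ is flat over $\Z_p$ and locally a complete intersection, of dimension $1+d^2[K:\Q_p]+g$.
\end{enumerate}
\end{cor}

\begin{proof}
The group $G_n$ is smooth of relative dimension $g$, with geometrically connected fibres. So (1) follows from the labelling of components in \cite[Theorem 6.5.1]{EG23}. In (2), both rings classify deformations of $\rb$ together with a lift of a given basis and a lift of the given level structure. Every representation occurs because $\X_{d,n}\to\X_d$ is surjective. By \cite[Theorem 1.1]{BIP}, $R^\square_{\rb}$ is a $\Z_p$-flat complete intersection of dimension $1+d^2+d^2[K:\Q_p]$. Thus (2) implies (3).
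\end{proof}

Let $\mathcal O$ be the ring of integers of a finite extension of $\Q_p$. Let $\widehat G\subset\GL_{d,\mathcal O}$ be a smooth closed subgroup scheme with reductive identity component and finite component group, such as a finite form of an $L$-group. Let $\X_{\widehat G}(A)$ be the groupoid of $\widehat G$-torsors on $\Spec\bA_A$, with commuting semilinear actions of $\vp$ and $\Gamma$, whose associated vector bundle lies in $\X_d(A)$. Stacks of this kind are studied in \cite{Lin,Min}.

\begin{cor}\label{groups}
There is a Noetherian adic $\mathcal O$-algebra $R_{\widehat G}$ with $\X_{\widehat G}\cong[\Spf R_{\widehat G}/G_n]$.
\end{cor}

\begin{proof}
By Theorem \ref{main}(1), it suffices to show that $\X_{\widehat G}\to\X_{d,\mathcal O}$ is affine and of finite type. The quotient $\GL_d/\widehat G$ is affine \cite[Theorems 9.4.1 and 9.7.6]{Alp14}. Embed it equivariantly as a closed subscheme of a finite free representation $W$ of $\GL_d$.

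The fibre over $M\in\X_d(A)$ classifies the $(\vp,\Gamma)$-invariant reductions of $M_{A'}$ to $\widehat G$. These are the elements of $W(M)_{A'}$ that are fixed by $\vp$, are fixed by $\Gamma$, and lie in the twist of $\GL_d/\widehat G$. By Lemma \ref{psi}(2), the first condition defines an affine $A$-scheme of finite type. The other two say that certain elements of finite projective $A'\ls T$-modules vanish. This amounts to the vanishing of their Laurent coefficients, and so defines a closed subscheme.
\end{proof}

\begin{remark}
The potentially crystalline and potentially semistable stacks of \cite[\S4.8]{EG23} are closed in $\X_{d,\mathcal O}$, and they are $p$-adic formal algebraic stacks of finite type. By Theorem \ref{main}, each is $[\Spf R'/G_n]$ for a quotient $R'$ of $R\otimes_{\Z_p}\mathcal O$ that is topologically of finite type over $\mathcal O$. The ring $R'$ interpolates Kisin's deformation rings of the given type as $\rb$ varies.
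\end{remark}

\appendix
\section{Reductive groups do not suffice}

The following observation is probably known to experts. It shows that one cannot take $n=0$ in Theorem \ref{main}, and that no other construction gives a presentation as in residue characteristic different from $p$.

\begin{prop}
If $d\geq2$, then $\mathcal Y=\Xr\otimes\Fb$ is not the quotient of an affine scheme of finite type by a reductive group.
\end{prop}

\begin{proof}
We use three facts from \cite[Theorems 6.5.1 and 6.6.3]{EG23}. The reducible representations are dense in $\mathcal Y$. Semisimple representations are closed points. Every representation specializes to its semisimplification.

Let $\mathcal Y_1$ be the closed locus on which the automorphism group has dimension at least $2$. Let $y$ be an irreducible representation of dimension $d$, for instance one induced from a suitable character of the unramified extension of degree $d$. Then $y$ is a closed point outside $\mathcal Y_1$.

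Disjoint closed invariant subsets of an affine scheme with an action of a reductive group are separated by an invariant function \cite[Appendix to Chapter 1]{MFK}. So if $\mathcal Y$ were such a quotient, it would have a global function $f$ that vanishes on $\mathcal Y_1$ and satisfies $f(y)=1$. For reducible $\rb$ we have $\rb^{\mathrm{ss}}\in\mathcal Y_1$, and hence $f(\rb)=f(\rb^{\mathrm{ss}})=0$. By density $f=0$, a contradiction.
\end{proof}

\begin{thebibliography}{GKKSW}

\bibitem[ACK]{ACK} L. \'Alvarez-C\'onsul and A. King, \emph{A functorial construction of moduli of sheaves}, Invent. Math. 168 (2007).

\bibitem[Alp14]{Alp14} J. Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. 1 (2014).

\bibitem[BIP]{BIP} G. B\"ockle, A. Iyengar and V. Pa\v{s}k\={u}nas, \emph{On local Galois deformation rings}, Forum Math. Pi 11 (2023).

\bibitem[CC98]{CC98} F. Cherbonnier and P. Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. 133 (1998).

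\bibitem[CC99]{CC99} F. Cherbonnier and P. Colmez, \emph{Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques d'un corps local}, J. Amer. Math. Soc. 12 (1999).

\bibitem[Chr79]{Chr79} G. Christol, \emph{Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. 9 (1979).

\bibitem[Col10]{Col10} P. Colmez, \emph{$(\vp,\Gamma)$-modules et repr\'esentations du mirabolique de $\GL_2(\Q_p)$}, Ast\'erisque 330 (2010).

\bibitem[DEG]{DEG} A. Dotto, M. Emerton and T. Gee, \emph{A categorical $p$-adic Langlands correspondence for $\GL_2(\Q_p)$}, arXiv:2603.26887.

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, \emph{Moduli of Langlands parameters}, arXiv:2009.06708.

\bibitem[Dri06]{Dri06} V. Drinfeld, \emph{Infinite-dimensional vector bundles in algebraic geometry: an introduction}, in The unity of mathematics, Progr. Math. 244, Birkh\"auser, 2006.

\bibitem[EG21]{EG21} M. Emerton and T. Gee, \emph{`Scheme-theoretic images' of morphisms of stacks}, Algebr. Geom. 8 (2021), 1--132.

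\bibitem[EG23]{EG23} M. Emerton and T. Gee, \emph{Moduli stacks of \'etale $(\vp,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215, Princeton University Press, 2023.

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique I}, Publ. Math. IH\'ES 4 (1960).

\bibitem[EGH]{EGH} M. Emerton, T. Gee and E. Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.

\bibitem[Fon90]{Fon90} J.-M. Fontaine, \emph{Repr\'esentations $p$-adiques des corps locaux I}, in The Grothendieck Festschrift II, Progr. Math. 87, Birkh\"auser, 1990, 249--309.

\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GKKSW]{GKKSW} A. Guzman, K. Kansal, I. Kountouridis, B. Savoie and X. Wang, \emph{Smoothness of components of the Emerton--Gee stack for $\GL_2$}, arXiv:2209.09439.

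\bibitem[Her98]{Her98} L. Herr, \emph{Sur la cohomologie galoisienne des corps $p$-adiques}, Bull. Soc. Math. France 126 (1998).

\bibitem[HJKLW]{HJKLW} E. O. Hjelle, L. Jaburi, R. Knak, H. Lee and S. Wang, \emph{Functions on irreducible components of the Emerton--Gee stack}, arXiv:2306.00141.

\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst and L. Xiao, \emph{Cohomology of arithmetic families of $(\vp,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

\bibitem[KS]{KS} K. Kansal and B. Savoie, \emph{Non-generic components of the Emerton--Gee stack for $\GL_2$}, arXiv:2407.07883.

\bibitem[Lee]{Lee} H. Lee, \emph{Spectral mod $p$ Satake isomorphism for $\GL_n$}, arXiv:2402.14011.

\bibitem[Lin]{Lin} Z. Lin, \emph{Moduli stacks of generalized $\vp$-modules}, arXiv:2304.05317.

\bibitem[LLHLM]{LLHLM} D. Le, B. V. Le Hung, B. Levin and S. Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

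\bibitem[MFK]{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

\bibitem[Min]{Min} Y. Min, \emph{Classicality of derived Emerton--Gee stack II: generalised reductive groups}, arXiv:2411.12661.

\bibitem[Pham]{Pham} D. Pham, \emph{The Emerton--Gee stack of rank one $(\vp,\Gamma)$-modules}, Doc. Math. 29 (2024), 733--746.

\bibitem[Ryd15]{Ryd15} D. Rydh, \emph{Noetherian approximation of algebraic spaces and stacks}, J. Algebra 422 (2015).

\bibitem[Ser68]{Ser68} J.-P. Serre, \emph{Groupes de Grothendieck des sch\'emas en groupes r\'eductifs d\'eploy\'es}, Publ. Math. IH\'ES 34 (1968).

\bibitem[Stacks]{Stacks} The Stacks project authors, \emph{The Stacks project}, \url{https://stacks.math.columbia.edu}.

\bibitem[WE18]{WE18} C. Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. 371 (2018).

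\bibitem[Zhu]{Zhu} X. Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

\end{thebibliography}

\end{document}
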